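\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\FG}{\mathfrak{G}}
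\newcommand{\wh}{\widehat}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Shtukas for Kac--Moody groups and\\ non-arithmetic analogs of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Reductions of Shimura varieties and moduli stacks of global $\FG$-shtukas come in towers with Hecke correspondences and a Rapoport--Zink uniformization. Both arise from an algebraic group over a global field. We show that in characteristic $p$ such towers also exist when there is no global field.

For every symmetrizable Kac--Moody group over a finite field we construct smooth moduli stacks of shtukas, with the completed Kac--Moody group as Hecke group. We uniformize their basic locus. Under explicit conditions on the finite field we prove that the tower is geometrically irreducible, that its ramification is bounded, and that its fundamental group is generated along finitely many rational curves. For many indefinite types, among them $E_{10}$, the quasi-isogeny group of a basic point is an infinite simple group up to finite groups, and every Hecke equivariant local system on the tower is geometrically constant. So these towers are non-arithmetic in a strong sense.

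\noindent
{\it Mathematics Subject Classification (2020)\/}: 11G09, (11G18, 14G35, 14M15, 20G44)
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\FG$ be a smooth affine group scheme with reductive generic fiber on a smooth projective curve over $\BF_q$. The moduli stacks of global $\FG$-shtukas, which go back to Drinfeld and Varshavsky~\cite{Var}, were developed by Arasteh Rad and Hartl~\cite{AH1,AH2} as counterparts of Shimura varieties. They proved a Serre--Tate theorem, constructed Rapoport--Zink spaces, and uniformized isogeny classes by quotients
\[
\Gamma\backslash\bigl(\CM\times J/K\bigr).
\]
Here $\CM$ is a Rapoport--Zink space, $J$ is the locally compact Hecke group, $K$ is the level, and $\Gamma$ is a group of quasi-isogenies. Hartl and Xu~\cite{HX} extended the uniformization, and V.~Lafforgue~\cite{Laf} obtained the Langlands parameterization from the cohomology of these stacks.

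This success raises the question how far the notion of a Shimura variety reaches in characteristic $p$. Over $\BC$ Hecke symmetry forces arithmeticity: an irreducible lattice in a semisimple Lie group with dense commensurator is arithmetic by Margulis~\cite{Marg}; see Mochizuki~\cite{Mo} for the consequences for curves. In characteristic $p$ the study of Hecke towers in their own right begins with Ihara~\cite{Ih}. For curves, Krishnamoorthy~\cite{Kr} asked whether \'etale correspondences without a core all come from Shimura varieties or their function field analogs. Every tower with a Rapoport--Zink uniformization that we know of is attached to an algebraic group over a global field. We show here that this is not forced.

Let $G$ be the Kac--Moody group over $\BF_q$ of a symmetrizable generalized Cartan matrix $A=(a_{ij})_{i,j\in I}$, and let $\CX$ be Kashiwara's thick flag scheme \cite{Kas} with its Frobenius $\sigma$. We fix a word $\ul i=(i_1,\ldots,i_d)$ containing every letter of $I$. A \emph{$G$-shtuka of type $\ul i$} is a chain $(x_0,\ldots,x_d)$ of points of $\CX$ such that $x_{j-1}$ and $x_j$ lie on a projective line of type $i_j$, and $x_d=\sigma x_0$. The locally compact completion $J$ of $\Gamma:=G(\BF_q)$ acts on the scheme $\Sht$ of these chains, and we set $\Sht_K:=[K\backslash\Sht]$ for compact open subgroups $K\subset J$. For affine $A$ one gets special fibers of the usual moduli stacks for the curve $\BP^1$; see Remark~\ref{RemAffine}. For indefinite $A$ there is no curve. Nevertheless we prove the following, where $M:=\max_{i\ne j}|a_{ij}|$.
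\begin{enumerate}
\item The $\Sht_K$ are smooth separated Deligne--Mumford stacks of dimension $d$, on which $J$ acts by finite \'etale correspondences (Theorem~\ref{ThmModuli}).
\item The basic locus is closed, and the completion of $\Sht_K$ along it is $\Gamma\backslash(\CM\times J/K)$ for a formal scheme $\CM$ locally formally of finite type (Theorem~\ref{ThmUnif}).
\item If $p>M$, every $\Sht_K$ is geometrically irreducible (Theorem~\ref{ThmIrred}).
\item If $q>(M+1)^d$, the ramification of the tower is bounded independently of $K$ (Theorem~\ref{ThmRam}). This is our substitute for finite volume.
\item For $\ul i=(1,\ldots,n)$ and large $q$, the geometric fundamental group of $\Sht_K$ is topologically finitely generated (Theorem~\ref{ThmLefschetz}).
\end{enumerate}

Our main result, Theorem~\ref{ThmMain}, concerns the situation of (e) when the Weyl group is neither finite nor affine, and $a_{ij}a_{ji}\ne2,3$ for all $i,j$. It says that \emph{every $J$-equivariant local system on the tower is geometrically constant}, whatever the local field of coefficients. In particular the tower carries no Hecke equivariant family of abelian varieties or of global shtukas with non-constant Tate modules. For instance, $E_{10}$ gives a ten-dimensional tower with all these properties over every $\BF_q$ with $q\ge11$; see Example~\ref{ExE10}.

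The definition of $\Sht$ imitates the compactified varieties of Deligne and Lusztig~\cite{DL}, and (a) is the usual argument with the Lang isogeny. For (b) we extend a finiteness theorem of Rapoport and Zink~\cite{RZ2}, in the case needed here, from Euclidean buildings to Kac--Moody buildings. For (d) we trivialize the whole tower on a disc of fixed radius. The principle that this bounds ramification is due to Fontaine~\cite{Fon} and Abbes and Saito~\cite{AS}, and Abrashkin~\cite{Abr} studied the ramification of unipotent Lang torsors of nilpotency class less than $p$. The proof of (e) is a concrete instance of the method of formal functions of Hironaka and Matsumura~\cite{HM}. It shows that an equivariant local system is controlled by a representation of $\Gamma$, to which we apply the simplicity theorem of Caprace and R\'emy~\cite{CR}.

We should say what is not done here. The legs of our shtukas do not move, and we obtain no Langlands correspondence for $G$. We also do not construct projective examples, and Theorem~\ref{ThmMain} starts in dimension three. So it does not answer the question of \cite{Kr} on curves.

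\subsection{Notation and Conventions}
We use the following symbols.
\begin{tabbing}
$\ul i=(i_1,\ldots,i_d)$\quad \=\kill
$\BF_q$, $k$\> a finite field of characteristic $p$ and its algebraic closure,\\[1mm]
$\sigma$\> the $q$-Frobenius of an $\BF_q$-scheme,\\[1mm]
$A=(a_{ij})$\> an indecomposable symmetrizable generalized Cartan matrix,\\[1mm]
$I=\{1,\ldots,n\}$\> its index set, where $n\ge2$,\\[1mm]
$M$\> the maximum of the $|a_{ij}|$ for $i\ne j$,\\[1mm]
$W$, $s_i$, $\ell$\> the Weyl group, its simple reflections and its length function,\\[1mm]
$\ul i=(i_1,\ldots,i_d)$\> a word in which every element of $I$ occurs.
\end{tabbing}
We fix a split torus $T$ over $\BF_q$ with linearly independent simple roots $\alpha_i$, and with simple coroots $\alpha_i^\vee$ forming part of a basis of $X_*(T)$, such that $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. We choose a weight $\rho$ with $\langle\rho,\alpha_i^\vee\rangle=1$ for all $i$, and write $\hgt$ for the height on the root lattice. Profinite groups are regarded as pro-constant group schemes. A subscript $k$ means base change to $k$.

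%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Shtukas for Kac--Moody Groups}

\subsection{Kac--Moody Groups and the Thick Flag Scheme}\label{SectKM}

We list the standard facts that we need. The groups are those of Tits~\cite{Ti}, Mathieu~\cite{Mat} and Rousseau~\cite{Rou}; see \cite[Chapters~7 and 8]{Marq}. The scheme $\CX$ is due to Kashiwara~\cite{Kas}; see Kato~\cite{Kat} for its form over $\BZ$. Below $L$ is any field containing $\BF_q$.

\begin{itemize}
\item[(K1)] Let $\CU_\BZ$ be the graded ring generated by the divided powers of the Chevalley generators $e_i$. The graded dual of $\CU_\BZ\otimes\BF_q$ is the coordinate ring of a group scheme $\wh U$, which is a projective limit of smooth connected unipotent groups. Its points are the group-like elements in the completion of $\CU_\BZ$. We write $x_i(t)=\exp(te_i)$ and $U_i=x_i(\BG_a)$. There are homomorphisms $\chi_i\colon\wh U\to\BG_a$ with $\chi_i(x_j(t))=\delta_{ij}t$. We put $\wh U^i=\ker\chi_i$.

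\item[(K2)] Let $L_i$ be the reductive group with maximal torus $T$ and roots $\pm\alpha_i$, with its homomorphism $\phi_i\colon\SL_2\to L_i$. The \emph{maximal Kac--Moody group} $\wh G(L)$ is generated by the $L$-points of the group schemes $\wh P_i=\wh U^i\rtimes L_i$. The \emph{minimal} group $G(L)$ is the subgroup generated by the $L_i(L)$. It contains the negative Borel subgroup $B^-(L)$. For $w\in W$ let $\dot w\in G(\BF_q)$ be a representative. The group $J:=\wh G(\BF_q)$ is locally compact, and $K_0:=\wh U(\BF_q)$ is an open pro-$p$ subgroup. We set $\Gamma:=G(\BF_q)$.

\item[(K3)] The \emph{thick flag scheme} $\CX$ is a separated $\BF_q$-scheme with a base point $o$ and with actions of the $\wh P_i$. These give an action of $\wh G(L)$ on $\CX_L$, and $\CX(L)=\wh G(L)/B^-(L)$. The map $u\mapsto uo$ is an open immersion $\wh U\to\CX$, and the translates $\dot w\wh Uo$ cover $\CX$. Each $x\in\CX(L)$ lies in $\wh U(L)\dot wo$ for exactly one $w=:w(x)\in W$. An element of $\wh P_i(L)$ fixes $w(x)$ or changes it to $s_iw(x)$. Hence $\ell(w(x))\le\ell(w)$ for $x\in\dot w\wh Uo$.

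\item[(K4)] For each $i$ there is an equivariant $\BP^1$-bundle $p_i\colon\CX\to\CX_i$ whose fiber through $o$ is $L_io$. Its fibers are called \emph{$i$-panels}. On the $i$-panel through $x\in\CX(L)$, the function $w(\,\cdot\,)$ takes the larger of the values $w(x)$ and $w(x)s_i$ at a single point, which is $L$-rational. It takes the smaller value everywhere else.

\item[(K5)] The Schubert varieties of dimension at most $r$ form a projective closed subscheme $\CF_r\subset\CX$. It is stable under $B^-(\BF_q)$, and consists of the points that can be joined to $o$ by at most $r$ panels. The \emph{thin flag variety} $\CF=\bigcup_r\CF_r$ satisfies $\CF(k)=G(k)o$ and $\CF(\BF_q)=\Gamma o$. Both sets are buildings of type $W$. We call their elements \emph{chambers} and denote the Weyl distance by $\delta$.

\item[(K6)] If $p>M$, the groups $U_i(\BF_q)$ generate $K_0$ topologically; see \cite[\S\,6]{Rou} and \cite[\S\,2]{CaR}.
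\end{itemize}

\subsection{The Moduli Stacks}

\begin{definition}
A \emph{chain of type $\ul i$} over an $\BF_q$-scheme $S$ is a tuple $\ul x=(x_0,\ldots,x_d)\in\CX(S)^{d+1}$ with $p_{i_j}(x_{j-1})=p_{i_j}(x_j)$ for $j=1,\ldots,d$. It is a \emph{$G$-shtuka} if $x_d=\sigma x_0$. The $G$-shtukas form a closed subscheme $\Sht\subset\CX^{d+1}$, which is stable under $J$. For a compact open subgroup $K\subset J$ we call $\Sht_K:=[K\backslash\Sht]$ the \emph{moduli stack of $G$-shtukas of level $K$}. We write $\ul o:=(o,\ldots,o)\in\Sht(\BF_q)$.
\end{definition}

\begin{remark}\label{RemAffine}
Let $A$ be the untwisted affine matrix of a split simply connected group $H$. Then $\CX$ classifies $H$-torsors on $\BP^1$ with a Borel reduction at $0$ and a trivialization on the formal disc at $\infty$. So $\Sht$ classifies iterated global shtukas with all legs at $0$, Iwahori level at $0$ and infinite level at $\infty$. Up to finite groups, $J$ is $H(\BF_q(\!(z^{-1})\!))$ and $\Gamma$ is $H(\BF_q[z,z^{-1}])$. This explains our terminology. It plays no role in the proofs.
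\end{remark}

The local model of $\Sht$ is the Bott--Samelson variety $Z$ of chains $\ul z$ with $z_d=o$. It is an iterated $\BP^1$-bundle of dimension $d$. Let $Z^\circ\subset Z$ be the non-empty open subset where $z_0\in\wh Uo$, and define $c\colon Z^\circ\to\wh U$ by $z_0=c(\ul z)o$. Let $V\subset\Sht$ be the open subset where $x_0\in\wh Uo$.

\begin{theorem}\label{ThmModuli}
The scheme $V$ is a $K_0$-torsor over $Z^\circ$, and the translates $\dot wV$ cover $\Sht$. Each $\Sht_K$ is a separated Deligne--Mumford stack, smooth of pure dimension $d$ over $\BF_q$. For $K'\subset K$ the morphism $\Sht_{K'}\to\Sht_K$ is finite \'etale of degree $[K:K']$, and $g\in J$ induces an isomorphism $\Sht_K\to\Sht_{gKg^{-1}}$.
\end{theorem}

\begin{proof}
A point of $V$ has $x_0=uo$ and $x_d=\sigma(u)o$ for a unique $u\in\wh U$. Then $\ul z:=\sigma(u)^{-1}\ul x$ lies in $Z^\circ$, and this identifies $V$ with
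\[
\bigl\{(u,\ul z)\in\wh U\times Z^\circ\colon\ \sigma(u)^{-1}u=c(\ul z)\bigr\}.
\]
By Lang's theorem this is a $K_0$-torsor over $Z^\circ$. The $\dot wV$ cover $\Sht$ by (K3).

Given $K$ and $w$, choose an open normal subgroup $K'\subset K$ contained in $\dot wK_0\dot w^{-1}$. It acts freely on each of the finitely many $K$-translates of $\dot wV$, with quotient finite \'etale over $Z^\circ$. So the open substack $[K\backslash K\dot wV]$ is the quotient of a smooth $d$-dimensional scheme by the finite group $K/K'$. Since $\Sht$ is separated and $K$ is profinite, the action map $K\times\Sht\to\Sht\times\Sht$ is integral. Hence $\Sht_K$ is separated. The remaining assertions are clear.
\end{proof}

Deformations are governed by the following counterpart of the theorems of Serre--Tate and Grothendieck--Messing. As in \cite{AH1}, the point is that Frobenius factors through a thickening.

\begin{proposition}\label{PropST}
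Let $\bar S\subset S$ be defined by an ideal whose $q$-th power is zero, and let $\sigma'\colon S\to\bar S$ be the resulting factorization of $\sigma$. The lifts to $S$ of a $G$-shtuka $(\bar x_0,\ldots,\bar x_d)$ over $\bar S$ are exactly the chains over $S$ which lift it and end in $x_d=\bar x_0\circ\sigma'$.
\end{proposition}

\begin{proof}
Every lift $x_0$ of $\bar x_0$ satisfies $\sigma x_0=\bar x_0\circ\sigma'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rapoport--Zink Spaces and Uniformization}

In this chapter functors and stacks are taken on schemes locally of finite type over $\BF_q$.

\begin{definition}
Let $M_r\subset\Sht$ be the closed subscheme where $x_0\in\CF_r$. It is closed in an iterated $\BP^1$-bundle over $\CF_r$, and hence projective. Put $M_\infty:=\bigcup_rM_r$. The \emph{Rapoport--Zink space} $\CM$ is the functor of those morphisms $S\to\Sht$ whose image lies, locally on $S$ and set-theoretically, in some $M_r$. The group $\Gamma$ acts on it. The \emph{basic locus} is the subset $\CB:=J\cdot M_\infty$ of $\Sht$.
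\end{definition}

Thus $M_\infty$ is the analog of a closed affine Deligne--Lusztig variety for $b=1$, and $\Gamma$ plays the part of the group of quasi-isogenies.

\begin{theorem}\label{ThmUnif}
The functor $\CM$ is a formal scheme, formally smooth and locally formally of finite type over $\BF_q$. The irreducible components of its reduced subscheme are projective. The basic locus is closed. If $\wh\CB_K$ denotes the formal completion of $\Sht_K$ along its image, then $(\ul x,g)\mapsto g^{-1}\ul x$ defines an isomorphism
\[
\Theta\colon\bigl[\Gamma\backslash(\CM\times J/K)\bigr]\;\xrightarrow{\ \sim\ }\;\wh\CB_K
\]
which is compatible with the Hecke action.
\end{theorem}

We begin the proof with two lemmas.

\begin{lemma}\label{LemShi}
Let $R\subset W$ be a finite set of reflections. Only finitely many $w\in W$ have the property that $wsw^{-1}\in R$ for every simple reflection $s$ with $ws<w$.
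\end{lemma}

\begin{proof}
The $m$-Shi arrangements are finite sets of walls, and every wall belongs to them for all large $m$. By \cite{DFHM}, see also \cite{PY}, each region of the $m$-Shi arrangement has a smallest element for the right weak order. Choose $m$ such that the arrangement contains the walls of $R$. Let $w$ be as in the lemma and let $u$ be the smallest element of its region. If $u\ne w$, then $u\le ws<w$ in the weak order for some $s$. The wall of $wsw^{-1}\in R$ then separates $u$ from $w$, which is impossible. So each of the finitely many regions contains at most one such $w$.
\end{proof}

\begin{lemma}\label{LemFinite}
There is an integer $r$ with $M_\infty=\Gamma\cdot M_r$.
\end{lemma}

\begin{proof}
Let $\ul x\in M_\infty(k)$. It is a gallery, possibly with repetitions, from $x_0$ to $\sigma x_0$ in the building $\CF(k)$. Let $y$ be a $\sigma$-fixed chamber at minimal distance from $x_0$, and put $w=\delta(x_0,y)$. Since $y\in\Gamma o$, it suffices to bound $\ell(w)$.

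Let $ws<w$, and let $P$ be the panel of type $s$ through $y$. It is stable under $\sigma$. The projection $\pr_P(x_0)$ is closer to $x_0$ than $y$ is, so it is not fixed by $\sigma$. Hence $\pr_P(x_0)\ne\pr_P(x_d)$, and there is a $j$ with $\pr_P(x_{j-1})\ne\pr_P(x_j)$. The $i_j$-panel $Q$ containing $x_{j-1}$ and $x_j$ therefore projects onto $P$.

The function $\delta(y,\,\cdot\,)$ takes the two values $v:=\delta(y,x_{j-1})$ and $vs_{i_j}$ on $Q$. A chamber $z$ has $\pr_P(z)=y$ if and only if $s\,\delta(y,z)>\delta(y,z)$. So the wall of $s$ separates $v$ from $vs_{i_j}$, that is, $v^{-1}sv=s_{i_j}$. Moreover $v=w^{-1}a$ with $\ell(a)<d$. Thus $wsw^{-1}=as_{i_j}a^{-1}$ is a reflection of length less than $2d$. Now apply Lemma~\ref{LemShi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmUnif}]
Fix $r$ as in Lemma~\ref{LemFinite}. For $g\in J$ the subscheme $gM_r$ depends only on $go$.

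\smallskip\noindent
\emph{Step 1. Representability.} A translate $\gamma M_r$ with $\gamma\in\Gamma$ can meet $M_{r'}$ only if $\gamma o$ lies in the finite set $\CF_{r+r'}(\BF_q)$. Remove from $M_\infty$ all $\gamma M_r$ with $\gamma o\notin\CF_m(\BF_q)$. What remains is contained in $M_{r+m}$ and meets every $M_{r'}$ in an open subset. These sets exhaust $M_\infty$ as $m$ grows. So $M_\infty$ with its reduced structure is a scheme locally of finite type, and each of its irreducible components lies in some $\gamma M_r$.

Let $N$ be an affine open subscheme of it contained in some $\dot wV$. The scheme $\dot wV$ is a projective limit of smooth schemes with finite \'etale transition maps. As $N$ is of finite type, it is immersed in one of them. The part of $\CM$ over $N$ is the completion of that smooth scheme along $N$. This proves the assertions on $\CM$.

\smallskip\noindent
\emph{Step 2. The basic locus is closed.} Suppose that $gM_r$ meets $\dot wV$. By (K3) and (K4) we have $\ell(w(go))\le\ell(w)+r$. So $go\in K_0\dot vo$ with $\ell(v)\le\ell(w)+r$. On $\dot wV$ the set $\CB$ therefore agrees with the union of the finitely many sets $K_0\dot vM_r$. These are closed because $K_0$ is profinite.

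\smallskip\noindent
\emph{Step 3. If $g\in J$ and $gM_\infty$ meets $M_\infty$, then $g\in\Gamma$.} Indeed, $gho=h'o$ for some $h,h'\in G(k)$. Hence $g\in h'B^-(k)h^{-1}\subset G(k)$, and $go$ is a $\sigma$-fixed point of $\CF(k)$. So $go\in\Gamma o$ and $g\in\Gamma B^-(\BF_q)=\Gamma$.

\smallskip\noindent
\emph{Step 4. $\Theta$ is fully faithful.} Let $S$ be connected and let $(\ul x,g)$ and $(\ul x',g')$ lie in $\CM(S)\times J$. An isomorphism between their images in $\Sht_K$ is an element $\kappa\in K$ with $\kappa g^{-1}\ul x=g'^{-1}\ul x'$. By Step~3 the element $\gamma=g'\kappa g^{-1}$ lies in $\Gamma$. So these $\kappa$ correspond bijectively to the $\gamma\in\Gamma$ with $\gamma\ul x=\ul x'$ and $\gamma gK=g'K$.

\smallskip\noindent
\emph{Step 5. $\Theta$ is surjective locally for the \'etale topology.} Let $S\to\wh\CB_K$ be given. As $\Sht\to\Sht_K$ is formally \'etale, we may assume that $S$ is reduced. Over a strict henselization $S'$ of $S$ the morphism lifts to $\ul x\colon S'\to\Sht$. The generic point of an irreducible component of $S'$ maps to a closed set of the form $gM_r$, and so does the whole component. All components contain the closed point. By Step~3 we may therefore translate $\ul x$ by an element of $J$ so that it factors through some $M_{r'}$. Since $M_{r'}$ and $\Sht_K$ are locally of finite presentation, this lift spreads out to an \'etale neighborhood.
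\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Monodromy and Ramification of the Tower}

\subsection{Irreducibility}

Let $\Sht^\circ\subset\Sht$ be the open subscheme on which all $x_j$ lie in $\wh Uo$. On it we write $x_j=u_jo$. The $i$-panel through $uo$ meets $\wh Uo$ in $uU_io$. So $u_j=u_{j-1}x_{i_j}(t_j)$ for unique $t_j$, and with $u=u_0$ we find
\begin{equation}\label{EqOpenCell}
\Sht^\circ=\bigl\{(u,t)\in\wh U\times\BA^d\colon\ u^{-1}\sigma(u)=\gamma(t)\bigr\},\qquad\gamma(t):=x_{i_1}(t_1)\cdots x_{i_d}(t_d).
\end{equation}
In particular $K_0\backslash\Sht^\circ=\BA^d$ is an open substack of $\Sht_{K_0}$, and $\ul o$ lies over $0\in\BA^d$.

\begin{theorem}\label{ThmIrred}
The subscheme $\Sht^\circ_k$ is dense in $\Sht_k$. If $p>M$, then $\Sht_K$ is geometrically irreducible for every $K$.
\end{theorem}

\begin{proof}
Let $F$ be the residue field at a generic point of $\Sht_k$, and let $\ul x\in\Sht(F)$ be the corresponding shtuka. By Theorem~\ref{ThmModuli} the space $\Omega^1_{F/k}$ has dimension $d$. Let $F_j\subset F$ be the subfield generated over $k$ by the coordinates of $x_j,\ldots,x_d$. Then $F_0=F$ and $F_d\subset F^q$. The point $x_{j-1}$ lies on a projective line over $F_j$, so $F_{j-1}$ is generated over $F_j$ by one element. The differentials of these $d$ elements span $\Omega^1_{F/k}$. Hence no $x_{j-1}$ is $F_j$-rational.

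By (K4), $w(x_{j-1})$ is the smaller of $w(x_j)$ and $w(x_j)s_{i_j}$. Since $w(x_0)=w(x_d)$, all $w(x_j)$ are equal to one element $w$, and $ws_{i_j}>w$ for all $j$. Every letter occurs in $\ul i$, so $w=1$. This proves the density.

Let $K_1\subset K_0$ be the stabilizer of the connected component of $\ul o$ in $\Sht^\circ_k$. It is a closed subgroup. Consider the line in $\Sht^\circ$ given by $u=x_{i_j}(y)$, $t_j=y^q-y$ and $t_l=0$ for $l\ne j$. It passes through $\ul o$ and is stable under $U_{i_j}(\BF_q)$. So $K_1=K_0$ by (K6). For $K\subset K_0$ the smooth scheme $K\backslash\Sht^\circ_k$ is thus connected, and hence irreducible. The case of general $K$ follows.
\end{proof}

\subsection{Bounded Ramification}

Let $w_m\in W$ be the Demazure product of $m$ copies of the word $\ul i$, that is, the largest element of $W$ which is the product of a subword. We set
\[
h_m:=\hgt(\rho-w_m\rho)\qquad\text{and}\qquad H:=\sum_{m\ge0}h_{m+1}\,q^{-m}.
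\]
From $\rho-s_iw\rho=\alpha_i+s_i(\rho-w\rho)$ one gets $1+\hgt(\rho-w\rho)\le(M+1)^{\ell(w)}$ by induction. So $H$ is finite whenever $q>(M+1)^d$.

\begin{theorem}\label{ThmRam}
Assume $H<\infty$. Let $F=k(\!(\pi)\!)$ with $v(\pi)=1$, let $e\ge0$, and let $t\in\BA^d(F)$ satisfy $v(t_j)\ge-e$ for all $j$. Let $K\subset K_0$ be an open normal subgroup, and let $F'$ be the residue field at a point of the fiber of $\Sht_K\to\Sht_{K_0}$ over $t$. Then the different of $F'/F$ satisfies
\[
v(\mathfrak d_{F'/F})\;\le\;1+e(1+H).
\]
In particular it is bounded independently of $K$.
\end{theorem}

The Kac--Moody relations enter through the following estimate.

\begin{lemma}\label{LemDegree}
Let $(j_1,\ldots,j_m)$ be a word and put $g=x_{j_1}(\tau_1)\cdots x_{j_{m-1}}(\tau_{m-1})$. In the completion of $\CU_\BZ[\tau_1,\ldots,\tau_{m-1},s]$ write
\[
g\,x_{j_m}(s)\,g^{-1}=1+\sum_{a\ge1}s^aY_a(\tau).
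\]
Let $1\le l\le m$ and let $w$ be the Demazure product of $(j_l,\ldots,j_m)$. Then the total degree of $Y_a$ in $\tau_l,\ldots,\tau_{m-1}$ is at most $a\cdot\hgt(\rho-w\rho)$.
\end{lemma}

\begin{proof}
We may compute over $\BC$, where $Y_a=Y^a/a!$ with $Y=\Ad(g)e_{j_m}$. So it suffices to treat $Y$. The factors of $g$ with index less than $l$ do not involve the variables in question, so we may assume $l=1$. A monomial of degree $b$ in $Y$ has a coefficient whose weight has height $b+1$. We therefore have to bound the heights of the weights of $Y$, and for this we may give the $\tau$'s complex values.

Each $x_j(\tau)$ lies in $B^-\cup B^-\dot s_jB^-$. So $g\in b_1\dot vB^-$ for some $b_1\in B^-(\BC)$ and some product $v$ of a subword of $(j_1,\ldots,j_{m-1})$. The parabolic subalgebra $\mathfrak p=\mathfrak b^-\oplus\BC e_{j_m}$ is stable under $B^-$, and hence $Y\in\Ad(b_1)\Ad(\dot v)\mathfrak p$. A positive weight $\beta$ of $\Ad(\dot v)\mathfrak p$ is made negative by $v'^{-1}$, where $v'$ is $v$ or $vs_{j_m}$. The positive roots with this property add up to $\rho-v'\rho$, and $v'\le w$ in the Bruhat order. So $\beta\le\rho-v'\rho\le\rho-w\rho$. Finally, $\Ad(b_1)$ does not raise weights.
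\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRam}]
Let $C$ be a completed algebraic closure of $F$. Fix a rational number $b>1+e(1+H)$, and let $R=C\langle\epsilon/\pi^b\rangle$ be the ring of the closed disc $v(\epsilon)\ge b$, with its Gauss valuation $v$. Substituting $\pi+\epsilon$ for $\pi$ defines a homomorphism $\varphi\colon F\to R$. Put $t':=\varphi(t)$. Then $v(t_j-t'_j)\ge b-1-e$.

\smallskip\noindent
\emph{Claim.} There is an $S\in\wh U(R)$ with $S=\gamma(t)\,\sigma(S)\,\gamma(t')^{-1}$.

\smallskip\noindent
For $m=Nd+j$ with $N\ge0$ and $1\le j\le d$, set $j_m=i_j$, $\tau_m=t_j^{q^N}$ and $\tau'_m=(t'_j)^{q^N}$. Let $g_m=x_{j_1}(\tau_1)\cdots x_{j_m}(\tau_m)$, define $g'_m$ likewise, and put $S_m=g_m(g'_m)^{-1}$. Then
\[
S_{m+d}=\gamma(t)\,\sigma(S_m)\,\gamma(t')^{-1}\qquad\text{and}\qquad
S_m=\bigl(g_{m-1}\,x_{j_m}(\tau_m-\tau'_m)\,g_{m-1}^{-1}\bigr)\cdot S_{m-1}.
\]
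We expand the bracket as in Lemma~\ref{LemDegree}. For $0\le r\le N$, the variables $\tau_l$ with $(N-r)d<l\le(N-r+1)d$ have valuation at least $-eq^{N-r}$. The total degree of $Y_a$ in them is at most $ah_{r+1}$. So all coordinates of $(\tau_m-\tau'_m)^aY_a$ with respect to a homogeneous basis of $\CU_\BZ$ have valuation at least
\[
a\,q^N(b-1-e)-a\,e\sum_{r=0}^Nq^{N-r}h_{r+1}\;\ge\;a\,q^N\bigl(b-1-e(1+H)\bigr).
\]
This is positive and tends to infinity with $m$. The coordinates of $S_m$ are therefore power-bounded and converge in $R$. The limit $S$ proves the claim.

\smallskip
Choose $u\in\wh U(C)$ with $u^{-1}\sigma(u)=\gamma(t)$. Then $u':=uS$ satisfies $u'^{-1}\sigma(u')=\gamma(t')$. By \eqref{EqOpenCell} the fiber over $t$ becomes a trivial torsor after base change along $\varphi$. So $\varphi$ extends to a homomorphism $\psi\colon F'\to R$.

Let $\varpi$ be a uniformizer of $F'$ and let $f(\pi,X)\in k[\![\pi]\!][X]$ be its minimal polynomial, which is an Eisenstein polynomial. The series $\xi(\epsilon):=\psi(\varpi)$ satisfies $f(\pi+\epsilon,\xi(\epsilon))=0$. Hence it is power-bounded, and $v(\xi'(0))\ge-b$. Differentiation at $\epsilon=0$ gives
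\[
\tfrac{\partial f}{\partial\pi}\bigl(\pi,\xi(0)\bigr)+\tfrac{\partial f}{\partial X}\bigl(\pi,\xi(0)\bigr)\cdot\xi'(0)=0.
\]
The first summand is a unit, and $\xi(0)$ is a conjugate of $\varpi$. Thus $v(\mathfrak d_{F'/F})=-v(\xi'(0))\le b$. Letting $b$ decrease finishes the proof.
\end{proof}

As for modular curves \cite{Ih}, the basic points now produce curves with many rational points.

\begin{corollary}\label{CorTower}
Assume $p>M$ and $H<\infty$. Choose distinct positive integers $m_1,\ldots,m_d$ prime to $p$, with maximum $e$. The equation
\[
u^{-1}\sigma(u)=x_{i_1}(z^{m_1})\cdots x_{i_d}(z^{m_d})
\]
defines a regular Galois extension of $\BF_q(z)$ with group $K_0$. The curve of every finite Galois subextension of degree $D$ has at least $D$ rational points, and its genus $g$ satisfies $2g-2\le D\,(e(1+H)-1)$.
\end{corollary}

\begin{proof}
By (K6) the map $(\chi_i)_i\colon K_0\to\BF_q^n$ is the Frattini quotient. The corresponding cover is given by $y_i^q-y_i=\sum_{j\colon i_j=i}z^{m_j}$ for $i\in I$. Each non-zero linear combination of the right hand sides has degree prime to $p$. So this cover is geometrically connected, and the geometric monodromy group is all of $K_0$. The point $z=0$ splits completely and only $z=\infty$ ramifies. Apply Theorem~\ref{ThmRam} and the Hurwitz formula.
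\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fundamental Groups and Non-Arithmeticity}

From now on $d=n$ and $\ul i=(1,\ldots,n)$. We set
\[
c_{ij}:=|a_{ij}|\ \text{ for }j<i,\qquad c_{ii}:=0,\qquad c_{ij}:=q\,|a_{ij}|\ \text{ for }j>i,
\]
and we will use the condition
\begin{equation}\label{EqStar}
\text{the matrix }Q:=(c_{ij}/q)\text{ has spectral radius less than }1.
\end{equation}
It holds for all large $q$, because $Q$ tends to a nilpotent matrix.

\subsection{Modular Equations}

Fix $i\in I$. We put $K^i:=\wh U^i(\BF_q)$ and take $\dot s_i:=\phi_i\bigl(\begin{smallmatrix}0&-1\\1&\;0\end{smallmatrix}\bigr)$, which normalizes $K^i$. With $y:=\chi_i(u)$, equation \eqref{EqOpenCell} gives
\[
K^i\backslash\Sht^\circ=\Spec\BF_q[y,\,t_j\colon j\ne i],\qquad t_i=y^q-y.
\]

\begin{lemma}\label{LemModular}
The element $\dot s_i$ preserves the open subset $y\ne0$ of $\Sht^\circ$, and acts on its quotient by $K^i$ as
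\[
y\longmapsto-1/y,\qquad t_j\longmapsto t_j\,y^{c_{ij}}\quad(j\ne i).
\]
\end{lemma}

\begin{proof}
It suffices to check this on field-valued points. Write $u_j=v_jx_i(y_j)$ with $v_j\in\wh U^i$. Then $y_j=y$ for $j<i$ and $y_j=y^q$ for $j\ge i$. In $\SL_2$ one computes $\dot s_ix_i(y)=x_i(-1/y)\,b(y)$ with $b(y):=\phi_i\bigl(\begin{smallmatrix}1/y&0\\1&y\end{smallmatrix}\bigr)\in B^-$. Hence $\dot s_iu_j=u'_j\,b(y_j)$, where $u'_j\in\wh U$ and $\chi_i(u'_j)=-1/y_j$. For $j\ne i$ we have $y_{j-1}=y_j$, and the root group of $-\alpha_i$ commutes with $U_j$. Therefore
\[
(u'_{j-1})^{-1}u'_j\;=\;b(y_j)\,x_j(t_j)\,b(y_j)^{-1}\;=\;x_j\bigl(t_j\,y_j^{-a_{ij}}\bigr).\qedhere
\]
\end{proof}

Let $N_i$ be obtained by glueing $\Spec\BF_q[y,t_j\colon j\ne i]$ and $\Spec\BF_q[y',t'_j\colon j\ne i]$ along $y'=-1/y$ and $t'_j=t_jy^{c_{ij}}$. We identify the two charts with $K^i\backslash\Sht^\circ$ and $K^i\backslash\dot s_i^{-1}\Sht^\circ$. By the lemma this gives an \'etale morphism $N_i\to\Sht_{K_0}$.

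For an $i$-panel $P$ through a chamber of $\CF(\BF_q)$, let $C_P\subset\Sht$ be the curve of the shtukas
\[
x_0=\ldots=x_{i-1}=x,\qquad x_i=\ldots=x_n=\sigma x\qquad\text{with }x\in P.
\]
It is a projective line in the basic locus, and it contains the constant chain at every rational point of $P$. For $P=L_io$ we write $C_i:=C_P$. This curve maps isomorphically onto the curve in $N_i$ on which all $t_j$ and $t'_j$ with $j\ne i$ vanish. The group $U_i(\BF_q)$ acts on it by translations of $y$.

\subsection{A Lefschetz Theorem}

Since $C_{i,k}$ is simply connected, the morphism $[U_i(\BF_q)\backslash C_{i,k}]\to\Sht_{K_0,k}$ induces a homomorphism
\[
\iota_i\colon U_i(\BF_q)\longrightarrow\pi_1(\Sht_{K_0,k},\ul o).
\]

\begin{theorem}\label{ThmLefschetz}
Assume \eqref{EqStar}. Then the images of $\iota_1,\ldots,\iota_n$ generate $\pi_1(\Sht_{K_0,k},\ul o)$ topologically, and every regular function on $\Sht_{K_0,k}$ is constant. If also $p>M$, then $\pi_1(\Sht_{K,k})$ is topologically finitely generated for every $K$.
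\end{theorem}

\begin{proof}
Let $S\to\Sht_{K_0,k}$ be a connected finite \'etale cover with a point $s$ over $\ul o$ which is fixed by the images of all $\iota_i$. We must show that it has degree one. The stack $S$ is smooth and connected, so the preimage of $\BA^n_k$ in $S$ is the spectrum of a domain $R$. Expansion at $s$ embeds $R$ into $k[\![t_1,\ldots,t_n]\!]$. It suffices to prove that the expansion $\hat h$ of each $h\in R$ is a polynomial.

Fix $i$. By assumption the cover has a section through $s$ over $[U_i(\BF_q)\backslash C_{i,k}]$. This stack contains the $t_i$-axis of $\BA^n_k$ as an open substack. The section extends uniquely to the formal neighborhood of that axis. So
\[
\hat h=\sum_\mu h_\mu(t_i)\prod_{j\ne i}t_j^{\mu_j}\qquad\text{with polynomials }h_\mu\in k[t_i].
\]
Compatibly with this, the section extends to the formal neighborhood of $C_i$ in $N_i$. On the pullback of $S$ to the second chart of $N_i$, the function $h$ is regular wherever $y'\ne0$. So $(y')^mh$ is regular on this pullback for some $m\ge0$, which we may choose independently of $i$. Hence
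\[
(y')^m\sum_\mu h_\mu(y^q-y)\;y^{-\sum_jc_{ij}\mu_j}\prod_{j\ne i}(t'_j)^{\mu_j}\;\in\;k[y'][\![t'_j\colon j\ne i]\!].
\]
This means that $q\deg h_\mu\le m+\sum_jc_{ij}\mu_j$ for all $\mu$.

Now let $i$ vary. Every exponent $\nu\in\BZ_{\ge0}^n$ which occurs in $\hat h$ satisfies $\nu\le\frac mq\mathbf 1+Q\nu$ componentwise, where $\mathbf 1=(1,\ldots,1)$. By iteration and \eqref{EqStar} we obtain
\[
\nu\;\le\;\tfrac mq\textstyle\sum_{l\ge0}Q^l\,\mathbf 1.
\]
So only finitely many $\nu$ occur, and $R=k[t_1,\ldots,t_n]$.

For a regular function $h$ on $\Sht_{K_0,k}$ we can take $m=0$, and then only $\nu=0$ occurs. The last assertion follows since $\pi_1(\Sht_{K\cap K_0,k})$ is open both in $\pi_1(\Sht_{K_0,k})$ and in $\pi_1(\Sht_{K,k})$.
\end{proof}

\subsection{Equivariant Local Systems}

\begin{definition}
Let $E$ be a non-archimedean local field of arbitrary characteristic and residue characteristic. A \emph{$J$-equivariant $E$-local system} is a lisse $E$-sheaf $\CV$ on $\Sht_{K_0,k}$, together with an action of $J$ on its pullback to $\Sht_k$ which lifts the action on $\Sht_k$ and extends the natural action of $K_0$.
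\end{definition}

In the affine case of Remark~\ref{RemAffine} there are many of these. The rational Tate module of the universal shtuka at any place other than $0$ is an example.

\begin{proposition}\label{PropGamma}
Assume \eqref{EqStar}, and assume $a_{ij}a_{ji}\ne2,3$ for all $i,j$. Let $\CV$ be a $J$-equivariant $E$-local system. Then $\Gamma$ acts naturally on the stalk $\CV_{\ul o}$. If all $U_i(\BF_q)$ act trivially, then $\CV$ is constant on $\Sht_{K_0,k}$.
\end{proposition}

\begin{proof}
For a chamber $x\in\CF(\BF_q)$ let $\CV_x$ be the stalk at the constant chain $(x,\ldots,x)$. The pullback of $\CV$ to a projective line $C_{P,k}$ is constant. This identifies the stalks at the rational chambers of $P$ with each other. So every gallery in $\CF(\BF_q)$ from $x$ to $x'$ defines an isomorphism $\CV_x\to\CV_{x'}$.

We claim that it is independent of the gallery. Buildings are simply $2$-connected \cite[Theorem~4.3]{Ron}, and residues of infinite dihedral type are trees. So it suffices to consider closed galleries in a residue of finite type $\{i,j\}$ with $i<j$. By our assumption this residue consists of the rational points of a flag variety $Y\subset\CF$ of type $A_1\times A_1$ or $A_2$. Let $S_Y$ be the variety of shtukas that lie in $Y$ and satisfy $x_{l-1}=x_l$ for $l\ne i,j$. It contains the curves $C_P$ for all rational panels $P$ of the residue.

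In type $A_1\times A_1$ we have $S_Y\cong\BP^1\times\BP^1$. In type $A_2$, a point of $S_Y$ is a point $a\in\BP^2$ together with a line through $a$ and $\sigma a$. So $S_Y$ is the blow-up of $\BP^2$ in its rational points. In both cases $S_{Y,k}$ is simply connected, and the claim follows.

Now let $\gamma\in\Gamma$ act by the given isomorphism $\CV_o\to\CV_{\gamma o}$, followed by transport back to $\CV_o$. This is a group action, because $\Gamma$ permutes the curves $C_P$. For $\gamma\in U_i(\BF_q)$ the transport can be taken along $C_i$. So the action of $U_i(\BF_q)$ is the monodromy of $\CV$ on $[U_i(\BF_q)\backslash C_{i,k}]$, and the last assertion follows from Theorem~\ref{ThmLefschetz}.
\end{proof}

\begin{theorem}\label{ThmMain}
Assume that the Coxeter group $W$ is neither finite nor affine, and that $a_{ij}a_{ji}\ne2,3$ for all $i,j$. Assume further that $p>M$, that $q\ge\max(4,n)$, and that \eqref{EqStar} holds. Then the tower $(\Sht_K)_K$ of smooth geometrically irreducible $n$-dimensional stacks has the following properties.
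\begin{enumerate}
\item Every continuous representation $J\to\GL_m(E)$ over a local field has finite image.
\item Every $J$-equivariant $E$-local system is constant on $\Sht_{K_0,k}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma'\subset\Gamma$ be generated by the groups $\phi_i(\SL_2(\BF_q))$. It is perfect since $q\ge4$, and $\Gamma=T(\BF_q)\Gamma'$. So it is the derived group of $\Gamma$. The theorem of Caprace and R\'emy~\cite{CR} states that $\Gamma'$ modulo its center is simple, provided that $W$ is irreducible, neither finite nor affine, and $\sum_{w\in W}q^{-\ell(w)}<\infty$. The series converges because $q\ge n$. Being perfect, and infinite simple modulo its center, $\Gamma'$ has no non-trivial finite quotient. It is finitely generated, and finitely generated linear groups are residually finite by Malcev's theorem. So every finite dimensional representation of $\Gamma'$ over a field is trivial.

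By (K6) the closure of $\Gamma'$ in $J$ contains $K_0$. Together with the finite group $T(\BF_q)$, which normalizes it, it therefore generates $J$. This proves (a). Since $U_i(\BF_q)\subset\Gamma'$, part (b) follows from Proposition~\ref{PropGamma}.
\end{proof}

\begin{remark}
By (a), the group $J$ does not embed continuously into the group of finite adelic points of any linear algebraic group over a global field. Part (b) excludes arithmetic structure at ``other places'' as well. Suppose that an abelian scheme or a global shtuka is given over $\Sht_{K_0,k}$, and that the action of $J$ lifts to an action by quasi-isogenies. Its rational Tate modules are then $J$-equivariant local systems, and hence constant.
\end{remark}

\begin{example}\label{ExE10}
Let $A$ be of type $E_{10}$, with any numbering of the nodes, and let $q\ge11$. Then $M=1$, so $p$ is arbitrary. As the diagram is a tree, $Q$ is conjugate by a diagonal matrix to $q^{-1/2}$ times its adjacency matrix. The latter has spectral radius at most $3$, so \eqref{EqStar} holds.

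The powers of the Coxeter element $c=s_1\cdots s_{10}$ are reduced by \cite{Sp}, so that $w_m=c^m$. The spectral radius of $c$ is Lehmer's number $1.176\ldots$; see \cite{McM}. Hence $H<\infty$, and all results of this article apply. We obtain a geometrically irreducible tower of dimension ten with Hecke correspondences, a Rapoport--Zink uniformization, bounded ramification and finitely generated fundamental groups, on which every equivariant local system is geometrically constant.
\end{example}

\begin{thebibliography}{DFHM}
\small

\bibitem[AS]{AS} A.~Abbes, T.~Saito: \emph{Ramification of local fields with imperfect residue fields}, Amer.\ J.\ Math.\ \textbf{124} (2002).

\bibitem[Abr]{Abr} V.~Abrashkin: \emph{Ramification filtration of the Galois group of a local field}, Amer.\ Math.\ Soc.\ Transl.\ Ser.~2 \textbf{166} (1995).

\bibitem[AH1]{AH1} E.~Arasteh Rad, U.~Hartl: \emph{Local $\BP$-shtukas and their relation to global $\FG$-shtukas}, M\"unster J.\ Math.\ \textbf{7} (2014).

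\bibitem[AH2]{AH2} E.~Arasteh Rad, U.~Hartl: \emph{Uniformizing the moduli stacks of global $\FG$-shtukas}, arXiv:1302.6351.

\bibitem[CaR]{CaR} I.~Capdeboscq, B.~R\'emy: \emph{On some pro-$p$ groups from infinite-dimensional Lie theory}, Math.\ Z.\ \textbf{278} (2014).

\bibitem[CR]{CR} P.-E.~Caprace, B.~R\'emy: \emph{Simplicity and superrigidity of twin building lattices}, Invent.\ Math.\ \textbf{176} (2009).

\bibitem[DL]{DL} P.~Deligne, G.~Lusztig: \emph{Representations of reductive groups over finite fields}, Ann.\ of Math.\ \textbf{103} (1976).

\bibitem[DFHM]{DFHM} M.~Dyer, S.~Fishel, C.~Hohlweg, A.~Mark: \emph{Shi arrangements and low elements in Coxeter groups}, Proc.\ London Math.\ Soc.\ \textbf{129} (2024).

\bibitem[Fon]{Fon} J.-M.~Fontaine: \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\BZ$}, Invent.\ Math.\ \textbf{81} (1985).

\bibitem[HX]{HX} U.~Hartl, Y.~Xu: \emph{Uniformizing the moduli stacks of global $G$-shtukas II}, arXiv:2309.17441.

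\bibitem[HM]{HM} H.~Hironaka, H.~Matsumura: \emph{Formal functions and formal embeddings}, J.\ Math.\ Soc.\ Japan \textbf{20} (1968).

\bibitem[Iha]{Ih} Y.~Ihara: \emph{Congruence relations and Shimura curves}, Proc.\ Sympos.\ Pure Math.\ \textbf{33}, Part~2 (1979).

\bibitem[Kas]{Kas} M.~Kashiwara: \emph{The flag manifold of Kac--Moody Lie algebra}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ.\ Press, 1989.

\bibitem[Kat]{Kat} S.~Kato: \emph{Frobenius splitting of thick flag manifolds of Kac--Moody algebras}, Int.\ Math.\ Res.\ Not.\ (2020).

\bibitem[Kri]{Kr} R.~Krishnamoorthy: \emph{Correspondences without a core}, Algebra Number Theory \textbf{12} (2018).

\bibitem[Laf]{Laf} V.~Lafforgue: \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J.\ Amer.\ Math.\ Soc.\ \textbf{31} (2018).

\bibitem[Marg]{Marg} G.~Margulis: \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

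\bibitem[Marq]{Marq} T.~Marquis: \emph{An introduction to Kac--Moody groups over fields}, European Math.\ Soc., 2018.

\bibitem[Mat]{Mat} O.~Mathieu: \emph{Construction d'un groupe de Kac--Moody et applications}, Compositio Math.\ \textbf{69} (1989).

\bibitem[McM]{McM} C.~McMullen: \emph{Coxeter groups, Salem numbers and the Hilbert metric}, Publ.\ Math.\ IH\'ES \textbf{95} (2002).

\bibitem[Moc]{Mo} S.~Mochizuki: \emph{Correspondences of hyperbolic curves}, J.\ Pure Appl.\ Algebra \textbf{131} (1998).

\bibitem[PY]{PY} P.~Przytycki, Y.~Yau: \emph{A pair of Garside shadows}, Algebr.\ Comb.\ \textbf{7} (2024).

\bibitem[RZ]{RZ2} M.~Rapoport, T.~Zink: \emph{A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag.\ Math.\ \textbf{10} (1999).

\bibitem[Ron]{Ron} M.~Ronan: \emph{Lectures on buildings}, Academic Press, 1989.

\bibitem[Rou]{Rou} G.~Rousseau: \emph{Groupes de Kac--Moody d\'eploy\'es sur un corps local, II. Masures ordonn\'ees}, Bull.\ Soc.\ Math.\ France \textbf{144} (2016).

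\bibitem[Spe]{Sp} D.~Speyer: \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{137} (2009).

\bibitem[Tit]{Ti} J.~Tits: \emph{Uniqueness and presentation of Kac--Moody groups over fields}, J.\ Algebra \textbf{105} (1987).

\bibitem[Var]{Var} Y.~Varshavsky: \emph{Moduli spaces of principal $F$-bundles}, Selecta Math.\ \textbf{10} (2004).

\end{thebibliography}

\end{document}
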